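\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,framed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{alg}{Algorithm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\E}{\mathsf{E}}
\newcommand{\prob}[1]{\mathsf{Pr}\left(#1\right)}

\title{Exact volume sampling in input-sparsity time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Volume sampling draws $k$ rows of an $m$-by-$n$ matrix $A$ with probability proportional to the squared volume that they span. Deshpande and Rademacher showed how to do this in $O(kmn^\omega\log n)$ arithmetic operations. We sample from exactly the same distribution in
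\[
\Ot(\nnz(A)+k^\omega)
\]
expected operations, for every $A$ and every $k\le\rank(A)$. The hidden factor is polylogarithmic in $m+n$ and does not depend on the entries of $A$. The main tool is a change of variables on the torus, which reduces exact determinantal sampling to polylogarithmically many linear systems. There are two further consequences:
\begin{enumerate}
\item In the same time we can choose $k$ rows whose span approximates $A$ with expected squared Frobenius error at most $k+1$ times that of the best rank-$k$ matrix.
\item A weighted random spanning tree can be sampled exactly in expected time nearly linear in the number of edges.
\end{enumerate}
\end{abstract}

\section{Introduction}

Volume sampling favors sets of rows that are long and far from linearly dependent. It was introduced in \cite{DRVW} to approximate a matrix by a few of its own rows. In machine learning it is known as the fixed-size determinantal point process, or $k$-DPP, and is used to select diverse subsets of data \cite{KT}. Random spanning trees are a special case.

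A sampler has to read the matrix, and it is natural to allow it some linear algebra on $k$-by-$k$ matrices. We show that, up to logarithmic factors, nothing more is needed, even if the output must have exactly the right distribution.

\section{Volume sampling and its cost}

We write $A_S$ for the rows of $A$ indexed by $S$, $\nnz(A)$ for the number of nonzero entries of $A$, and $\omega$ for an exponent of matrix multiplication.

\begin{definition}
Let $A\in\RR^{m\times n}$ and $1\le k\le\rank(A)$. A volume sample is a random $k$-subset $S\subseteq[m]$ with probability proportional to $\det(A_SA_S^T)$.
\end{definition}

Let $\pi_S(A)$ be the projection of the rows of $A$ onto the row space of $A_S$, and let $A_{(l)}$ be a best rank-$l$ approximation to $A$. The following bound is the reason for using volume sampling in row-subset selection. For $l=k$, no choice of $k$ rows achieves a better worst-case factor \cite{DRVW}.

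\begin{theorem}\cite{DRVW,GS}\label{thm:css}
For a volume sample $S$ of size $k$ and any $l\le k$,
\[
\E\norm{A-\pi_S(A)}_F^2\le\frac{k+1}{k+1-l}\norm{A-A_{(l)}}_F^2 .
\]
\end{theorem}

Deshpande and Rademacher found a polynomial-time sampler by expressing marginal probabilities through characteristic polynomials.

\begin{theorem}\cite{DR}\label{thm:DR}
A volume sample can be drawn in $O(kmn^\omega\log n)$ arithmetic operations.
\end{theorem}

Guruswami and Sinop \cite{GS} reduced this to $O(kmn^2)$. The spectral method \cite{HKPV,KT} costs $O(mn^2)$, including a singular value decomposition. Derezi\'nski \cite{Der} reached $O(\nnz(A)\log m)+\operatorname{poly}(n)$ for the process of \emph{random} size, up to a slight rescaling of $A$, and asked whether the same is possible for fixed size. For $k=n$ there is an exact sampler of cost $\Ot(mn+n^4)$ \cite{DWH}; see \cite{KO} for a recent account of the regime $k\ge n$. Given access to the entries of $AA^T$, Calandriello, Derezi\'nski and Valko \cite{CDV} sample exactly in time $\Ot(mk^{6.5}+k^{9.5})$. In that model, the best bound that we know of is for approximate sampling.

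\begin{theorem}\cite{ALV}
Given the matrix $AA^T$, one can sample within total variation distance $m^{-O(1)}$ of volume sampling in time $\Ot(mk^{\omega-1})$.
\end{theorem}

\subsection{Our results}

We count arithmetic operations, comparisons, square roots and draws of a uniform number in $[0,1]$ at unit cost. The input is the list of nonzero entries of $A$. The notation $\Ot$ hides a fixed power of $\log(m+n)$.

\begin{theorem}[exact volume sampling]\label{thm:main}
Given $A\in\RR^{m\times n}$ and $1\le k\le\rank(A)$, a volume sample of size $k$ can be drawn exactly in $\Ot(\nnz(A)+k^\omega)$ expected operations.
\end{theorem}

In particular, the guarantee of Theorem \ref{thm:css} is available at this cost with no loss in the constant. The theorem also answers the question of \cite{Der} up to logarithmic factors, with $k^\omega$ in place of $\operatorname{poly}(n)$.

The first term is the size of the input. As for the second, volume sampling is at least as hard as testing a $k$-by-$k$ integer matrix $M$ for singularity, for which no exponent below $\omega$ is known. To see this, let $H\ge1$ bound the entries of $M$, and stack $M$ on top of $\epsilon I$ with $\epsilon=(2kH)^{-2k}$. The rows of $M$ are chosen with probability $0$ if $M$ is singular, and with probability $1/\det(I+\epsilon^2(M^TM)^{-1})\ge1/2$ otherwise.

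The proof has two parts. The first samples a square submatrix whose size is left free.

\begin{theorem}[minors of random size]\label{thm:free}
Given $A$ and an integer $r\ge1$, one can draw a pair $(S,T)$ with $|S|=|T|$ and probability exactly proportional to $\det(A_{S,T})^2$. The expected cost is always polynomial in $m+n$. It is $\Ot(\nnz(A)+m+n+r^\omega)$ if $\E|S|\le r$.
\end{theorem}

The idea is to solve $x+K\psi(x)=u$, where $K$ is the kernel of the process, $\psi$ is a triangle wave and $u$ is uniformly random. The Jacobian of this equation is the generating polynomial of the process. As a result, the slopes of $\psi$ at the solution are distributed exactly as a noisy observation of a sample. Logarithmically many observations reveal the sample, and each is found by a contracting iteration.

The second part fixes the size. Rejecting until $|S|=k$, as in \cite{CDV}, can lose a factor $\sqrt k$. We instead hide the sample inside a small sketch of $A$ and change its size there.

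Several ingredients have precedents. Revealing a sample through noisy observations is a localization scheme in the sense of \cite{CE}. Tilings whose tiles have volumes given by minors appear in \cite{ABKS,McD}, and \cite{GBV} uses zonotope tilings to sample with probability proportional to unsquared volume. Padding a sample with a Poisson number of independent vectors comes from \cite{Der}, the search for a good scale from \cite{CDV}, and preconditioning by sketches on both sides from \cite{DMY}. We have not found our torus equation used as a sampler before.

The first part also applies to graphs. Previously, spanning trees could be sampled exactly in almost-linear time \cite{Sch}, or approximately in nearly linear time \cite{ALOVV}.

\begin{theorem}[spanning trees]\label{thm:trees}
In a connected graph with edge set $E$ and arbitrary positive weights, a spanning tree can be drawn with probability exactly proportional to the product of its weights in $\Ot(|E|)$ expected operations.
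\end{theorem}

\section{Preliminaries and notation}

Put $N=m+n$. The submatrix of $A$ with columns $T$ is $A_{*T}$, and $\norm{\cdot}$ is the Euclidean or spectral norm. Inverses, Cholesky factors and characteristic polynomials of $d$-by-$d$ matrices cost $\Ot(d^\omega)$ \cite[Chapter 16]{BCS}.

An event holds \emph{with high probability} if it fails with probability at most $N^{-c}$, where $c$ can be made any constant by enlarging the constants in the algorithm. Such failures will never affect the output distribution. They lead to expected costs that are polynomial in $N$ and in Poisson variables of polynomial mean, with exponents independent of $c$. We therefore ignore them in time estimates.

\subsection{The distribution of minors}

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the squared singular values of $A$, padded with zeros, and let $p_j=\lambda_j/(1+\lambda_j)$. By the Cauchy--Binet formula,
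\[
e_j(A):=\sum_{|S|=|T|=j}\det(A_{S,T})^2
\]
is the $j$-th elementary symmetric function of the $\lambda_i$. Define
\[
Z(A)=\sum_{j\ge0}e_j(A)=\det(I+AA^T),\qquad \nu_A(S,T)=\frac{\det(A_{S,T})^2}{Z(A)},\qquad q_A(j)=\frac{e_j(A)}{Z(A)} .
\]
The \emph{size} $|S|$ of a sample from $\nu_A$ has law $q_A$. This is the law of a sum of independent Bernoulli variables with means $p_j$. We write
\[
\delta(A)=\sum_jp_j,\qquad t(A)=\sum_{j>k}p_j .
\]
By interlacing, deleting rows or columns cannot increase $t$.

\begin{lemma}\label{lem:size}
Let $\xi$ have law $q_A$.
\begin{enumerate}
\item[(a)] $q_A(k)\le3/\sqrt{t(A)}$.
\item[(b)] If $\prob{\xi\le k}\ge1/3$, then $\delta(A)\le5k$.
\item[(c)] If $\prob{\xi\le k}\ge1/3$ and $\prob{\xi\ge k}\ge1/3$, then $q_A(k)=\Omega(1/\sqrt{1+t(A)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h=\sum_{j\le k}(1-p_j)$, and let $\sigma^2=\sum_jp_j(1-p_j)$ be the variance of $\xi$. Then $\delta-k=t-h$ and $\sigma^2\le\min(\delta,t+h)$. Also $\sigma^2\ge\frac12\min(t,h)$, as one sees by considering whether $p_k\ge1/2$.

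(a) Fourier inversion gives $q_A(k)\le\frac1{2\pi}\int_{-\pi}^{\pi}e^{-\sigma^2(1-\cos\theta)}d\theta\le1/\sigma$. This is at most $2/\sqrt t$ if $h\ge t/2$. Otherwise $\delta-k\ge t/2$ and $\sigma^2\le3t/2$, so Chebyshev's inequality gives $q_A(k)\le\min(1,6/t)\le3/\sqrt t$.

(b) Chebyshev's inequality gives $\delta-k\le\sqrt3\sigma\le(\delta+3)/2$, so $\delta\le2k+3$.

(c) In the same way $h-t\le\sqrt3\sigma\le(\sigma^2+3)/2$, whence $\sigma^2\le4t+3$. A mode $j$ satisfies $q_A(j)\ge\frac34/(4\sigma+1)$. Suppose $j\le k$. The sequence $q_A$ is log-concave, so $q_A(j)q_A(k+i)\le q_A(k)q_A(j+i)$ for all $i\ge0$. Summing over $i$ gives $q_A(j)/3\le q_A(k)$. The case $j>k$ is symmetric.
\end{proof}

It is convenient to number the rows and columns together by $[N]$, and to regard $(S,T)$ as one subset $X\subseteq[N]$. Put
\[
L=\begin{pmatrix}0&A\\-A^T&0\end{pmatrix},\qquad K=L(I+L)^{-1}.
\]
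The principal minor $\det L_{X,X}$ equals $\det(A_{S,T})^2$ if $|S|=|T|$, and is zero otherwise. Hence $\nu_A(X)=\det L_{X,X}/\det(I+L)$. Since $L$ is skew-symmetric, $\norm{(I+L)x}^2=\norm x^2+\norm{Lx}^2$, so $\norm K\le1$. For every matrix $D$,
\begin{equation}\label{eq:factor}
I+LD=(I+L)\bigl(I+K(D-I)\bigr).
\end{equation}

\subsection{Sparse sketches}

For an integer $1\le r\le N^{O(1)}$, put $d(r)=\lceil c_0r\log^3N\rceil$ with $c_0$ a large constant. A \emph{sketch of order $r$} is a matrix whose number of columns is Poisson with mean $d=d(r)$. Its entries are independent, equal to each of $\pm\sqrt{r/d}$ with probability $1/(2r)$, and zero otherwise. A column $f$ satisfies $\E ff^T=I/d$. With high probability there are at most $2d$ columns, and each row has $\Ot(1)$ nonzero entries.

A \emph{pair of sketches of order $r$} consists of a sketch $F$ of order $r$ with $m$ rows and an independent sketch $G$ of order $d(r)$ with $n$ rows. The matrix $F^TAG$ then has dimensions $\Ot(r)$ and costs $\Ot(\nnz(A)+N+r^2)$ to compute.

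Sketches can be generated exactly in our model. The gaps between nonzero entries are geometric and are found by binary search. For a Poisson variable of mean one, propose $j\ge0$ with probability $2^{-j-1}$ and accept with probability $2^{j-1}/j!$.

The next two lemmas are versions of standard facts \cite{CNW,CEMMP}. We fix a sufficiently small absolute constant $0<\eta\le1/50$.

\begin{lemma}\label{lem:sketch}
If $\norm B\le1$, $\norm B_F^2\le2r$ and $F$ is a sketch of order $r$, then $\norm{B^T(FF^T-I)B}\le\eta$ with high probability.
\end{lemma}
\begin{proof}
We may assume that $B$ has at most $N$ columns. Condition on the number of columns of $F$, which is $(1\pm\eta/4)d$ with high probability. Let $f$ be a column. By Chernoff's bound, the rows of $B$ in the support of $f$ have total squared length $O(\log N)$ with high probability. Hoeffding's inequality for vectors with random signs then gives $\norm{B^Tf}^2\le R$ with high probability, where $R=O((r/d)\log^2N)$.

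Replace the term $B^Tff^TB$ by zero whenever this bound fails. As $\norm f^2\le N$ always, the expectation of the sum changes by at most $\eta/4$. By the matrix Bernstein inequality \cite{Tro}, the truncated sum is farther than $\eta/2$ from its expectation with probability at most $2N\exp(-\Omega(\eta^2/R))$. Now take $c_0$ large.
\end{proof}

\begin{lemma}\label{lem:tail}
If $k\le r$, $\delta(A)\le2r$ and $F$ is a sketch of order $r$, then $t(F^TA)\ge t(A)/12$ with probability at least $0.9$.
\end{lemma}
\begin{proof}
Assume $t=t(A)>0$ and put $\rho=t/k$. Let $B=A(I+A^TA)^{-1/2}$. The matrix $M=B^TB$ has eigenvalues $p_j$. Let $\mu_1\ge\mu_2\ge\cdots$ be those of $M'=B^TFF^TB$. Apply Lemma \ref{lem:sketch} to $B$ and to $B(M+\rho I)^{-1/2}$, whose squared Frobenius norm is at most $k+t/\rho=2k$. With high probability,
\[
\norm{M'}\le2,\qquad \pm(M'-M)\preceq\eta(M+\rho I).
\]
Since $F^TB$ is $F^TA$ times a contraction, $p_j(F^TA)\ge\mu_j/(1+\mu_j)\ge\mu_j/3$. It suffices to show $\sum_{j>k}\mu_j\ge t/4$.

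If $\sum_{k<j\le11k}p_j\ge t/2$, then $\sum_{k<j\le11k}\mu_j\ge(1-\eta)t/2-10\eta t\ge t/4$.

Otherwise, let $M_\perp$ and $M'_\perp$ be the compressions to the span of the eigenvectors of $M$ with index above $11k$. Then $\tr M_\perp\ge t/2$ and $\norm{M_\perp}\le\rho/10$, so $\norm{M'_\perp}\le\rho/8$. A column $f$ satisfies $\E\langle b,f\rangle^4\le(r+3)\norm b^4/d^2$ for every $b$. By Minkowski's inequality, the Poisson sum $\tr M'_\perp$, whose mean is $\tr M_\perp$, therefore has variance at most $(r+3)(\tr M_\perp)^2/d$. It is thus at least $3t/8$ with probability $0.95$. By interlacing, $\sum_{j>k}\mu_j\ge\tr M'_\perp-k\norm{M'_\perp}\ge t/4$.
\end{proof}

\section{Sampling minors by solving linear systems}\label{sec:free}

We give the algorithm in outline and prove it correct. The two subsections then implement its steps.

Let $\psi(x)=\frac12\operatorname{dist}(x,\ZZ)$, applied to vectors coordinatewise. This function has period $1$ and slopes $\pm1/2$. The following lemma is the basis of the algorithm.

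\begin{lemma}\label{lem:torus}
For every $u\in\RR^N$, the equation $x+K\psi(x)=u$ has a unique solution. Let $u$ be uniform in $[0,1)^N$ and put $w_i=1+\psi'(x_i)$. Then, for every $v\in\{\frac12,\frac32\}^N$,
\begin{equation}\label{eq:obs}
\prob{w=v}=2^{-N}\sum_X\nu_A(X)\prod_{i\in X}v_i .
\end{equation}
Moreover, each $x_i \bmod 1$ has density at most $3/2$.
\end{lemma}
\begin{proof}
The map $x\mapsto u-K\psi(x)$ is $\frac12$-Lipschitz, so it has a unique fixed point. Thus $\Psi(x)=x+K\psi(x)$ is a bijection of $\RR^N$. It commutes with integer translations, so it induces a Lipschitz bijection of the torus $\RR^N/\ZZ^N$.

Up to a null set, the torus is the union of $2^N$ open cubes of side $1/2$, one for each value $v$ of $w$. On the cube for $v$, the map $\Psi$ is affine. By \eqref{eq:factor}, its Jacobian there is
\[
\det\bigl(I+K(\diag(v)-I)\bigr)=\frac{\det(I+L\diag(v))}{\det(I+L)}=\sum_X\nu_A(X)\prod_{i\in X}v_i .
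\]
By the change of variables formula, this is the density of $x\bmod1$ on that cube, which proves \eqref{eq:obs}. The density is a mixture of product densities whose factors are at most $3/2$. This proves the last claim.
\end{proof}

\begin{framed}
\begin{alg}\label{alg:free}
{\bf Sampling a minor of random size}
\end{alg}
\noindent Input: $A\in\RR^{m\times n}$.

\noindent Output: a sample from $\nu_A$.
\begin{enumerate}
\item Initialize $B\leftarrow A$. Repeat $\ell=O(\log N)$ times:
\begin{enumerate}
\item Draw $w$ as in Lemma \ref{lem:torus}, using the kernel $K$ of $B$.
\item For each $i\in[N]$, multiply the row or column of $B$ numbered $i$ by $\sqrt{w_i}$.
\end{enumerate}
\item Let $X_0$ be the set of $i$ for which $w_i=3/2$ in more than $5\ell/8$ of the rounds.
\item With probability $\nu_B(X_0)$, output $X_0$. Otherwise, output a sample from $\nu_B$ conditioned on being different from $X_0$.
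\end{enumerate}
\end{framed}

\begin{prop}\label{prop:free}
The output of Algorithm \ref{alg:free} has law $\nu_A$, and it equals $X_0$ with high probability. If $\delta(A)\le r$, then with high probability $|X_0|$ and all values of $\delta(B)$ are $O(r+\log N)$.
\end{prop}
\begin{proof}
Consider a hidden $X\sim\nu_A$. Given $X$, generate $\ell$ independent observations $w$, each with law $2^{-N}\prod_{i\in X}w_i$. In other words, the coordinates are independent, and $w_i=3/2$ has probability $3/4$ for $i\in X$ and $1/2$ for $i\notin X$.

By Bayes' rule, each observation multiplies the conditional probability of $X$ by a quantity proportional to $\prod_{i\in X}w_i$. Step 1(b) multiplies the squared minor indexed by $X$ by the same product. So the conditional law of $X$ given the observations is always $\nu_B$, and by \eqref{eq:obs} the next observation has the law used in step 1(a). Step 3 draws from $\nu_B$. Hence the observations and the output have the same joint law as the observations and $X$. Hoeffding's inequality gives $\prob{X\ne X_0}\le Ne^{-\ell/32}$.

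By Chernoff's bound, the size of $X$ is at most some $r'=O(r+\log N)$ with high probability. This bounds $|X_0|$. Also, $\delta(B)$ is the conditional expectation of the size, so it is at most $r'+N\prob{\text{size}>r'\mid\text{observations}}$. By Markov's inequality, this is at most $r'+1$ with high probability.
\end{proof}

\subsection{Applying the kernel with a certified error}

Exact sampling needs a solver that is never wrong. We also want its cost to be independent of the condition number of $A$.

\begin{lemma}\label{lem:solve}
Given $A$, $r\le N$, $y$ and $\epsilon=N^{-O(1)}$, one can compute a vector that is always within $\epsilon\norm y$ of $Ky$. The expected cost is always polynomial, and it is $\Ot(\nnz(A)+N+r^\omega)$ if $\delta(A)\le r$.
\end{lemma}
\begin{proof}
It suffices to approximate $x^*=(I+L)^{-1}y=y-Ky$. Draw a pair of sketches $F,G$ of order $r$. Put $\Pi=\diag(F,G)$, $D=\Pi\Pi^T$ and $\Delta=K(D-I)$. The matrix $\Pi^TL\Pi$ is skew-symmetric of dimension $\Ot(r)$, and
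\[
(I+LD)^{-1}=I-L\Pi(I+\Pi^TL\Pi)^{-1}\Pi^T .
\]
So this inverse exists and can be applied within the stated cost. Starting from $x^{(0)}=0$, iterate
\[
h^{(i)}=(I+LD)^{-1}\bigl(y-(I+L)x^{(i)}\bigr),\qquad x^{(i+1)}=x^{(i)}+h^{(i)} .
\]
By \eqref{eq:factor}, $x^*-x^{(i)}=(I+\Delta)h^{(i)}$. Since $\norm K\le1$, we always have
\[
\norm{x^*-x^{(i)}}\le(2+\norm\Pi_F^2)\norm{h^{(i)}} .
\]
Stop when the right side is at most $\epsilon\norm y$. If that does not happen within $O(\log N)$ steps, use Gaussian elimination. The answer is then always correct.

Suppose $\delta(A)\le r$. We claim that, with high probability, $\norm{\Delta^i}\le N^{O(1)}4^{-i}$ for all $i$. Given the claim, the Neumann series bounds $\norm{(I+\Delta)^{-1}}$ by $N^{O(1)}$, and bounds the norm of $x^*-x^{(i)}=\Delta^i(I+\Delta)^{-i}x^*$ by $N^{O(1)}3^{-i}\norm y$. So the iteration stops in time.

To prove the claim, write
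\[
K=\begin{pmatrix}K_1&Y\\-Y^T&K_2\end{pmatrix},\quad K_1=AA^T(I+AA^T)^{-1},\quad K_2=A^TA(I+A^TA)^{-1},\quad Y=A(I+A^TA)^{-1}.
\]
Here $YY^T\preceq K_1\preceq I$, $Y^TY\preceq K_2\preceq I$ and $\tr K_1=\tr K_2\le r$. Put
\[
E_1=FF^T-I,\quad E_2=GG^T-I,\quad P=K_1^{1/2},\quad Q=(K_2+Y^TFF^TY)^{1/2}.
\]
Lemma \ref{lem:sketch} gives $\norm{PE_1P}\le\eta$, and hence $\norm{F^TY}\le\norm{F^TP}\le\sqrt2$. As $F$ has at most $2d(r)$ columns, it follows that $\norm Q^2\le3$ and $\norm Q_F^2\le5d(r)$. Applying the lemma to $G$ and $Q/\sqrt3$ gives $\norm{QE_2Q}\le3\eta$. By the definition of $Q$, each of $Y$, $F^TY$ and $K_2^{1/2}$ has the form $\Theta Q$ with $\norm\Theta\le1$.

For $x=(x_1,x_2)\in\RR^m\times\RR^n$, define
\[
\alpha=\norm{x_1}+\norm{F^Tx_1},\qquad\beta=\norm{PE_1x_1},\qquad\zeta=\norm{QE_2x_2},
\]
and use primes for the same quantities at $x'=\Delta x$. We have
\[
x_1'=P(PE_1x_1)+YE_2x_2,\qquad x_2'=-(F^TY)^TF^Tx_1+Y^Tx_1+K_2E_2x_2 .
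\]
The second formula shows that $x_2'=Qz$ for some $z$ with $\norm z\le\alpha+\zeta$. Using also $PE_1Y=(PF)(F^TY)-PY$, we get
\[
\alpha'\le3\beta+2\zeta,\qquad\beta'\le\eta\beta+3\zeta,\qquad\zeta'\le3\eta(\alpha+\zeta).
\]
The $3$-by-$3$ matrix of these coefficients is nilpotent at $\eta=0$, so its spectral radius is below $1/4$ for small $\eta$. Initially $\alpha,\beta,\zeta\le N^{O(1)}\norm x$, and at every step $\norm{x'}\le\alpha'+\sqrt3(\alpha+\zeta)$. The claim follows.
\end{proof}

\subsection{Making the discrete choices exactly}

\begin{prop}\label{prop:implement}
Algorithm \ref{alg:free} can be implemented with $O(\log^2N)$ products with the kernels $K$, each to guaranteed accuracy $N^{-O(1)}$, one exact solve with $L_{X_0,X_0}$, a constant number of products with $L$, and $\Ot(N)$ further expected operations. Here $K$ and $L$ belong to the current matrix $B$, which is stored through its row and column weights.
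\end{prop}
\begin{proof}
In step 1(a), iterate $x\leftarrow u-K\psi(x)$ from $x=u$. If each product has error at most $\epsilon$, the error after $i$ iterations is at most $2^{-i}\sqrt N+2\epsilon$. So $O(\log N)$ iterations give a guaranteed error $N^{-c}$. If every coordinate is farther than the error bound from $\frac12\ZZ$, we know $w$ exactly. Otherwise, compute $K$ explicitly and keep iterating until this is so. By the density bound in Lemma \ref{lem:torus}, error $\epsilon'$ is insufficient with probability $O(N\epsilon')$. The extra expected cost is therefore $O(1)$ for large $c$.

For step 3 we need a coin of probability $\nu_B(X)$, where $X=X_0$. If $L_{X,X}$ is singular, this probability is zero. Otherwise let $I_X$ be the coordinate projection onto $X$, and put
\[
M=I_{\bar X}+LI_X,\qquad M'=I_X+LI_{\bar X},\qquad H=M^{-1}(I+L)=I+M^{-1}M'.
\]
Since $M'M^T+MM'^T=L+L^T=0$, the matrix $M^{-1}M'$ is skew-symmetric. Hence $\norm{Hz}\ge\norm z$ for all $z$, and $H^{-1}$ maps the unit ball into itself. For $z$ uniform in the unit ball,
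\[
\prob{\norm{Hz}\le1}=\frac1{|\det H|}=\frac{\det L_{X,X}}{\det(I+L)}=\nu_B(X).
\]
Computing $Hz$ takes one solve with $L_{X,X}$ and two products with $L$. To generate $z$, assume that $N$ is even, adding a zero row if necessary. The squared lengths of the $N/2$ coordinate pairs are the first $N/2$ spacings of $N/2$ uniform numbers. Their directions are independent and uniform on the circle, and are obtained by rejection from a square.

If the coin fails, decide the membership of $1,\dots,N$ one at a time. For $X_1\subseteq X_2$, the sum of $\det L_{X,X}$ over $X_1\subseteq X\subseteq X_2$ equals $\det\bigl((L+I_{\bar X_1})_{X_2,X_2}\bigr)$. Subtracting the term of $X_0$ when it is present gives the required conditional probabilities. This costs $O(N^4)$, and with high probability it is not needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
We may assume $r\le N$. Combine Propositions \ref{prop:free} and \ref{prop:implement} with Lemma \ref{lem:solve}, called with parameter $\min(N,O(r+\log N))$. The solve with $L_{X_0,X_0}$ costs $\Ot(|X_0|^\omega)$.
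\end{proof}

The case in which $k$ is the number of columns follows by rescaling.

\begin{corollary}\label{cor:full}
Given $B\in\RR^{m\times k}$ and a number $0<\beta\le\lambda_k(B)$, a volume sample of $k$ rows of $B$ can be drawn in $\Ot(\nnz(B)+m+k^\omega)$ expected operations.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:free} to $\sqrt{k/\beta}\,B$ with $r=k$, until the size is $k$. Each attempt succeeds with probability at least $(k/(k+1))^k\ge1/e$.
\end{proof}

\section{Sampling exactly $k$ rows}\label{sec:fixed}

Even for the best scaling of $A$, the probability $q_A(k)$ may be only about $1/\sqrt{t(A)}$. We recover this factor by passing to a sketch $C$, where $q_C(k)$ can be computed, and accepting with probability $\gamma q_C(k)$ for $\gamma\approx\sqrt{t(A)}$. The difficulty is that this number may exceed $1$. We rule that out by a test on the part of $C$ that is independent of the sample.

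The test uses a computable substitute $\hat t(C)$ for $t(C)$. If $C$ has $a$ rows, round each $\lambda_j(C)$ down to the largest strictly smaller number among $1,\frac12,\dots,2^{-\lceil\log_2a\rceil}$, or to $0$ if there is none. Let $\hat t(C)$ be the value of $t$ for these rounded numbers. Then
\begin{equation}\label{eq:that}
t(C)/2-1\le\hat t(C)\le t(C).
\end{equation}
Descartes' rule of signs is exact for real-rooted polynomials, so shifts of the characteristic polynomial of $CC^T$ count the eigenvalues above each threshold. Thus $\hat t(C)$, like $q_C(k)$, costs $\Ot(d^\omega)$ when the dimensions of $C$ are at most $d$.

\begin{framed}
\begin{alg}\label{alg:fixed}
{\bf One trial of volume sampling}
\end{alg}
\noindent Input: $A\in\RR^{m\times n}$ and $1\le k\le\rank(A)$.

\noindent Output: a volume sample of size $k$, or failure.
\begin{enumerate}
\item Rescale $A$ as in Lemma \ref{lem:tune}. Pick $\tau$ uniformly from $\{0,1,2,4,8,\dots\}\cap[0,5k]$, and put $\gamma=\max(1,\sqrt\tau/3)$.
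\item Draw $(F,G)$ with density $Z(C)/Z(A)$ relative to a pair of sketches of order $10k$, where $C=F^TAG$.
\item Continue with probability $\min(1,\gamma q_C(k))$, and otherwise fail. Draw $(U,V)$ from $\nu_C$ conditioned on size $k$.
\item Let $C_0$ be $C$ without the rows $U$ and the columns $V$. Fail if $\hat t(C_0)<\tau$.
\item Output a volume sample of $k$ rows of the $m$-by-$k$ matrix $AG_{*V}$.
\end{enumerate}
\end{framed}

Let $\mathcal F$ and $\mathcal G$ be the laws of one column of each of the two sketches, and let $d_1,d_2$ be the mean numbers of columns. If $B$ has $j$ rows and $G'\sim\mathcal G^j$, expanding the determinant gives
\begin{equation}\label{eq:mean}
\E\det(BG')^2=j!\,d_2^{-j}\det(BB^T),
\end{equation}
and likewise for $\mathcal F$. Let $\mathcal M$ be the measure on quadruples $(F,G,U,V)$ with $|U|=|V|$ obtained by weighting the law of a pair of sketches by $\det(C_{U,V})^2$.

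\begin{lemma}\label{lem:poisson}
The part of $\mathcal M$ with $|U|=j$ has mass $e_j(A)$. After normalization, it consists of three independent pieces. The selected columns $(F',G')=(F_{*U},G_{*V})$ have density proportional to $\det(F'^TAG')^2$ relative to $\mathcal F^j\times\mathcal G^j$. The other columns form an ordinary pair of sketches. The selected columns are interleaved with the others uniformly at random.
\end{lemma}
\begin{proof}
Apply the identity $\frac{d^a}{a!}\binom aj=\frac{d^j}{j!}\cdot\frac{d^{a-j}}{(a-j)!}$ to the number of columns of each sketch. This gives the factorization, with total mass $(d_1d_2)^j(j!)^{-2}\,\E\det(F'^TAG')^2$. By \eqref{eq:mean} and the Cauchy--Binet formula, this is $e_j(A)$.
\end{proof}

\begin{prop}\label{prop:fixed}
Whatever the outcome of step 1, the output of a successful trial is exactly a volume sample of $A$. If the rescaled matrix satisfies the hypothesis of Lemma \ref{lem:size}(c), the trial succeeds with probability $\Omega(1/\log(2k))$.
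\end{prop}
\begin{proof}
Fix the scale and $\tau$. If a quadruple passes step 4, then $t(C)\ge t(C_0)\ge\tau$, so $\gamma q_C(k)\le1$ by Lemma \ref{lem:size}(a). Relative to an ordinary pair of sketches, such a quadruple is therefore produced with density
\[
\frac{Z(C)}{Z(A)}\cdot\frac{\gamma e_k(C)}{Z(C)}\cdot\frac{\det(C_{U,V})^2}{e_k(C)}=\frac{\gamma}{Z(A)}\det(C_{U,V})^2 .
\]
So the successful quadruples have measure $\gamma\mathcal M/Z(A)$, restricted to $|U|=k$ and $\hat t(C_0)\ge\tau$. By Lemma \ref{lem:poisson}, the last condition is independent of the selected columns. Given success, $G'=G_{*V}$ thus has density proportional to $e_k(AG')=\sum_S\det(A_SG')^2$ relative to $\mathcal G^k$. Step 5 then outputs $S$ with probability proportional to $\E_{\mathcal G^k}\det(A_SG')^2$. By \eqref{eq:mean}, this is proportional to $\det(A_SA_S^T)$.

The same calculation shows that the probability of success is
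\[
\gamma\,q_A(k)\,\prob{\hat t(C_0)\ge\tau},
\]
where $C_0$ comes from an ordinary pair of sketches. Under the stated hypothesis, $t=t(A)\le\delta(A)\le5k$. Apply Lemma \ref{lem:tail} to $A$, and then to $(F^TA)^T$, for which $\delta\le2d_1$ with high probability. Together with \eqref{eq:that}, this gives $\hat t(C_0)\ge t/288-1$ with probability at least $3/4$. With probability $\Omega(1/\log(2k))$, step 1 picks the largest available $\tau\le\max(0,t/288-1)$. For this choice $\gamma=\Omega(\sqrt{1+t})$, and Lemma \ref{lem:size}(c) shows that the probability of success is $\Omega(1)$.
\end{proof}

It remains to implement steps 1, 2 and 3.

\subsection{Choosing the scale}

\begin{lemma}\label{lem:tune}
In $\Ot(\nnz(A)+N+k^\omega)$ expected operations one can find $s>0$ such that, with high probability, $\sqrt sA$ satisfies the hypothesis of Lemma \ref{lem:size}(c).
\end{lemma}
\begin{proof}
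Let $C=F^TAG$ for a pair of sketches of order $k$. Apply Lemma \ref{lem:sketch} to the top $k$ left singular vectors of $A$, and then to the top $k$ right singular vectors of $F^TA$. With high probability $\lambda_k(A)/4\le\lambda_k(C)\le N^{O(1)}\lambda_k(A)$. The ratio $\beta=e_k(C)/e_{k-1}(C)$ lies between $\lambda_k(C)/k$ and $N\lambda_k(C)$. Hence $s_0=1/(40N^2\beta)$ satisfies
\[
N^{-O(1)}\le s_0\lambda_k(A)\le1/(10N).
\]

Let $\phi(s)$ be the probability that a sample from $\nu_{\sqrt sA}$ has size at least $k$. The function $\phi$ is nondecreasing, $\phi(s_0)\le0.1$, and $\phi(s)\ge0.9$ when $s\lambda_k(A)\ge10k$. To test a scale, draw $O(\log N)$ samples by Theorem \ref{thm:free} with $r=10k$. Call the scale \emph{high} if at least half have size at least $k$, and \emph{low} otherwise. We call $s_0$ low without testing it. With high probability, high scales have $\phi\ge0.4$ and low scales have $\phi\le0.6$.

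Double the scale from $s_0$ until it is high. Then bisect until a low $s^-$ and a high $s^+$ satisfy $s^+/s^-\le1+1/(20N)$. This takes $O(\log N)$ tests. Between $s^-$ and $s^+$ the Bernoulli means $p_j$ change by at most $1/20$ in total, so $0.4\le\phi(s^+)\le0.65$. Return $s^+$. If $e_k(C)=0$, or the search exceeds its allotted number of tests, return $s=1$.

Every tested scale is at most twice a low one. By Lemma \ref{lem:size}(b), it therefore has $\delta\le10k$, and each sample has the stated cost.
\end{proof}

\subsection{Planting a sample in a sketch}

The following lemma replaces sampled coordinate vectors by sketch columns, one at a time.

\begin{lemma}\label{lem:plant}
Let $B\in\RR^{j\times n}$ have rank $j$, and let $T$ be a random $j$-set with probability proportional to $\det(B_{*T})^2$. Let $\mathcal D$ be the law of a column of a sketch of order $r$. From $T$ one can generate $G'$ with density proportional to $\det(BG')^2$ relative to $\mathcal D^j$. The expected cost is polynomial. If $j=\Ot(r)$, it is $\Ot(\nnz(B)+n+j^\omega)$, and with high probability every row of $G'$ has $\Ot(1)$ nonzero entries.
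\end{lemma}
\begin{proof}
Order $T$ at random as $i_1,\dots,i_j$, and start with the corresponding coordinate vectors as the columns of $G'$. We maintain the following invariant. After $l$ steps, $G'$ has density proportional to $\det(BG')^2$, relative to $\mathcal D$ in the first $l$ columns and to counting measure on coordinate vectors in the others.

At step $l$, condition on the other columns. As a function of column $l$, the determinant is a linear form $\langle y,\cdot\rangle$. Up to a scalar, $y=B^Tz$, where $z^T$ is row $l$ of $(BG')^{-1}$. The index $i_l$ equals $i$ with conditional probability $y_i^2/\norm y^2$.

Draw a set $R_0\subseteq[n]$ containing each index independently with probability $1/r$, and let $R=R_0\cup\{i_l\}$. The law of $R$ has density $r\norm{y_R}^2/\norm y^2$ relative to that of $R_0$. Next draw signs $\varepsilon\in\{\pm1\}^R$ with probability $2^{-|R|}\langle y_R,\varepsilon\rangle^2/\norm{y_R}^2$. This can be done one sign at a time: if the signed sum so far is $b$, choose $\varepsilon_i$ with probability proportional to $(b+\varepsilon_iy_i)^2$ plus the sum of the squares of the remaining coordinates of $y_R$.

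The vector $g=\sqrt{r/d(r)}\,\varepsilon$, extended by zeros, has density $d(r)\langle y,g\rangle^2/\norm y^2$ relative to $\mathcal D$. The marginal density of the other columns is proportional to $\norm y^2$. Thus using $g$ as column $l$ preserves the invariant.

Given $z$, computing $y_R$ and $Bg$ costs $O(j+|R|+\nnz(B_{*R}))$. The indices $i_l$ are distinct. So if $j=\Ot(r)$, then with high probability each index lies in $\Ot(1)$ of the sets $R$. This gives the sparsity claim, and bounds the cost of everything except the vectors $z$.

We obtain those by recursion, as in block Gaussian elimination. To process an interval of steps, we are given the corresponding rows of the current inverse. Split them into halves $H_1$ and $H_2$. Process the first half, and let $Y$ be the resulting new columns of $BG'$. The rows needed for the second half are now
\[
H_2-H_2Y(H_1Y)^{-1}H_1 .
\]
Indeed, these rows annihilate $Y$ and agree with $H_2$ on all unchanged columns. The matrix $H_1Y$ is invertible because $BG'$ remains so. An interval of length $b$ costs $\Ot(jb^{\omega-1})$, and the total over all intervals is $\Ot(j^\omega)$.
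\end{proof}

To carry out step 2 of Algorithm \ref{alg:fixed}, draw $(S,T)\sim\nu_A$ by Theorem \ref{thm:free} with $r=10k$, and let $j$ be its size. Apply Lemma \ref{lem:plant} to $A_S$ and $T$, with $\mathcal D=\mathcal G$. By \eqref{eq:mean}, given $j$, the pair $(S,G')$ has density proportional to $\det(A_SG')^2$. We may therefore apply the lemma again, to $(AG')^T$ and $S$, with $\mathcal D=\mathcal F$. This gives $(F',G')$ with density proportional to $\det(F'^TAG')^2$.

Now interleave these columns at random with an independent pair of sketches. By Lemma \ref{lem:poisson}, the resulting quadruple has law $\mathcal M/Z(A)$. Forgetting which columns were planted leaves $(F,G)$ with density $Z(C)/Z(A)$, as required.

If $\delta(A)\le5k$, then $j=O(k+\log N)$ with high probability. The rows of $F$ and $G$ then have $\Ot(1)$ nonzero entries, and $C$ has dimensions $\Ot(k)$. So step 2, including the computation of $AG$ and $C$, costs $\Ot(\nnz(A)+N+k^\omega)$.

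\subsection{Sampling from the small matrix}

We avoid an eigendecomposition, which cannot be computed exactly in our model.

\begin{lemma}\label{lem:small}
If $C$ has dimensions at most $d$ and rank at least $k$, one can sample from $\nu_C$ conditioned on size $k$ in $\Ot(d^\omega)$ expected operations.
\end{lemma}
\begin{proof}
Let $M=C^TC$. Keller-Gehrig's algorithm \cite{KG}, \cite[Section 16.6]{BCS} finds, in $\Ot(d^\omega)$ operations, an invertible $H$ such that $H^{-1}MH$ is block upper triangular with companion matrices on the diagonal. In particular, it is upper Hessenberg. Factor $H=QR$ with $Q$ orthogonal and $R$ upper triangular. Then $J=Q^TMQ$ is Hessenberg and symmetric, hence tridiagonal. Cholesky factorization gives $J=B^TB$ with $B$ bidiagonal. (A zero pivot has a zero row beside it, as $J$ is positive semidefinite.)

The bipartite graph of a bidiagonal matrix is a path, so each minor of $B$ has at most one nonzero term. Draw a $k$-edge matching of this path with probability proportional to the product of the squared entries. Dynamic programming over the position and the number of edges does this in $O(dk)$ operations. By the Cauchy--Binet formula, the set $T$ of matched columns has probability proportional to $\det J_{T,T}$, which is the Gram determinant of $(CQ)_{*T}$.

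Use Corollary \ref{cor:full} to draw $U$ from the rows of $(CQ)_{*T}$. Its probability is proportional to $\sum_T\det((CQ)_{U,T})^2=\det(C_UC_U^T)$. Use the corollary again to draw $V$ from the rows of $C_U^T$. In both calls, take $\beta$ to be the reciprocal of the trace of the inverse Gram matrix.
\end{proof}

\begin{theorem}[same as Theorem \ref{thm:main}]
Given $A\in\RR^{m\times n}$ and $1\le k\le\rank(A)$, a volume sample of size $k$ can be drawn exactly in $\Ot(\nnz(A)+k^\omega)$ expected operations.
\end{theorem}
\begin{proof}
Delete zero rows and columns, so that $N\le2\nnz(A)$. Run independent trials of Algorithm \ref{alg:fixed} until one succeeds. By Proposition \ref{prop:fixed} and Lemma \ref{lem:tune}, the output is exact and the expected number of trials is $O(\log(2k))$.

Steps 1--4 have the stated expected cost by the three preceding subsections. For step 5, the matrix $AG_{*V}$ has $\Ot(\nnz(A))$ nonzero entries with high probability. Since $C_{U,V}=F_{*U}^TAG_{*V}$ is invertible,
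\[
\lambda_k(AG_{*V})\ge\norm{F_{*U}}_F^{-2}\norm{C_{U,V}^{-1}}_F^{-2}>0,
\]
so Corollary \ref{cor:full} applies. Wald's identity bounds the total expected cost.
\end{proof}

\section{Random spanning trees}

Proposition \ref{prop:implement} needs only linear solves, which are faster for graphs. We use the following result \cite{ST,KS}, where $B$ is a weighted incidence matrix and $P$ is the orthogonal projection onto its column space. Given $y$ and $\epsilon=|E|^{-O(1)}$, one can find in time $\Ot(|E|)$ a vector $z$ in that space such that $\norm{Py-z}\le\epsilon\norm y$ with high probability.

\begin{proof}[Proof of Theorem \ref{thm:trees}]
Let $B$ be the signed edge--vertex incidence matrix, with one vertex deleted and each row multiplied by the square root of its weight. For a spanning tree $\mathcal T$, $\det(B_{\mathcal T})^2$ is the product of its weights. All other maximal minors vanish. Products with $B_{\mathcal T}^{-1}$ and its transpose take linear time, by traversing the tree.

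Fix a spanning tree $\mathcal T_0$ and put $A=B_{E\setminus\mathcal T_0}B_{\mathcal T_0}^{-1}$, so that $N=|E|$. For $\mathcal T=(\mathcal T_0\setminus T)\cup S$, we have $\det(A_{S,T})^2=\det(B_{\mathcal T})^2/\det(B_{\mathcal T_0})^2$. Thus $\nu_A$ is the required distribution. We run Algorithm \ref{alg:free} without forming $A$. Its rescalings multiply the weights outside $\mathcal T_0$ by $w_e$ and divide those inside by $w_e$, so the current matrix always comes from a weighted graph.

Products with $L$ take linear time. The matrix $A_{S,T}$ is invertible exactly when $\mathcal T$ is a spanning tree, and its inverse is then a submatrix of $B_{\mathcal T_0}B_{\mathcal T}^{-1}$. So the exact solve also takes linear time.

It remains to apply $K$. If $(I+L)x=y$, then $y=(Ax_2,x_2)+(x_1,-A^Tx_1)$, which is the decomposition $y=Py+(y-Py)$. Hence $Ky=y-x$ agrees with $Py$ outside $\mathcal T_0$ and with $y-Py$ on $\mathcal T_0$. Compute an approximation $z$ to $Py$ as above. To certify it, take a maximum-weight spanning tree $\mathcal T_1$ and put $B_1=BB_{\mathcal T_1}^{-1}$. This matrix contains an identity submatrix, and its entries are at most $1$ in absolute value. Its singular values therefore lie in $[1,N]$, and
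\[
\norm{Py-z}\le\norm{B_1^T(y-z)}\le N\norm{Py-z}.
\]
The middle quantity takes linear time to compute. In the unlikely event that it is too large, use Gaussian elimination. The theorem now follows from Propositions \ref{prop:free} and \ref{prop:implement}.
\end{proof}

\section{Discussion}

Exact volume sampling costs, up to logarithmic factors, one reading of the input and one multiplication of $k$-by-$k$ matrices. Several questions remain.
\begin{itemize}
\item We have not tried to minimize the logarithmic factors. Can the term $\nnz(A)$ be freed of them while the sampler stays exact?
\item Our bounds count exact operations on real numbers, and they hold in expectation. We have not analyzed bit complexity or numerical stability.
\item The algorithm of \cite{DR} can be derandomized to attain the factor $k+1$ deterministically. Our result does not speed up that algorithm. Is there a deterministic selection algorithm with a cost close to ours?
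\end{itemize}

\end{document}
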